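\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=30truemm]{geometry}
\usepackage{hyperref}

\title{A note on reducible fibers of stable families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ord}{ord}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fJ}{\mathfrak{J}}
\newcommand{\Q}{\mathbb{Q}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{stepa}{Step}
\newtheorem{stepb}{Step}

\begin{document}

\begin{abstract}
We prove a Moriwaki-type inequality for stable families of any dimension over a curve: the CM degree bounds the volumes of all components of a fiber except the largest one, with a constant depending only on the dimension and the coefficients of the boundary.
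\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All varieties in this note are complex.

A stable family $f\colon (X,\Delta)\to C$ of $n$-dimensional pairs over a projective curve (Definition \ref{defn--stable}) has two basic invariants. They are the volume $v$ of its fibers and its CM degree
$$h(f)=(K_{X/C}+\Delta)^{n+1}.$$
For curves of genus $g$, the CM degree restricts the singular fibers in two ways. By the slope inequality of Cornalba--Harris \cite{ch} and Xiao \cite{xiao}, it bounds the number of nodes. By the inequalities of Zhang \cite{zhang} and Moriwaki \cite{moriwaki}, it also bounds the size of the pieces into which a fiber can break. Indeed, if $\delta_i$ is the number of nodes of type $i$ on the relatively minimal model, then Moriwaki's inequality reads
$$h(f)\geq \frac{g-1}{2g+1}\,\delta_0+\sum_{1\leq i\leq g/2}\Bigl(\frac{12i(g-i)}{2g+1}-1\Bigr)\delta_i.$$
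Thus splitting off a curve of genus $i\leq g/2$ contributes at least a fixed multiple of $i$ to $h(f)$, however large $g$ is.

In higher dimension, the CM line bundle is ample on the moduli space for each fixed $v$ (Patakfalvi--Xu \cite{px}), and there are slope inequalities comparing $h(f)$ with the degrees of direct images (Codogni--Tasin--Viviani \cite{ctv}). These results do not involve the components of the fibers. We ask whether $h(f)$ bounds those components in every dimension, uniformly in $v$, and we show that it does.

Call an irreducible component $B$ of a fiber {\em small} if its volume $\vol(B)=(K_{X/C}+\Delta)^n\cdot B$ is at most $v/2$. Every fiber has at most one component that is not small.

\begin{thm}[Main result]\label{thm--main}
Let $n$ be a positive integer and let $I\subset[0,1]\cap\Q$ be a DCC set. There is a number $\gamma>0$, depending only on $n$ and $I$, with the following property. If $f\colon (X,\Delta)\to C$ is a stable family of relative dimension $n$ and the coefficients of $\Delta$ lie in $I$, then
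$$\sum_{B}k(B)\sqrt{\vol(B)}\leq \gamma\, h(f).$$
Here $B$ runs over the small components of all fibers, and $k(B)\geq 1$ is the least thickness of a node joining $B$ to another component.

In particular, if one component of largest volume is discarded from each fiber, then the remaining components have total volume at most $\gamma^2h(f)^2$.
\end{thm}

Thickness is defined in Definition \ref{defn--node}. The constant does not depend on $v$, on the genus of $C$, or on the Cartier index of $K_{X/C}+\Delta$. The largest component has to be discarded, because $h(f)$ does not bound $v$ (Example \ref{exam--abelian}).

The main part of the proof is the next inequality, which is the direct analogue of those of Zhang and Moriwaki. In it, $\delta(B)$ is the volume of the locus where $B$ meets the other components, weighted by inverse thickness, and $\epsilon(B)$ is the Seshadri constant at a general point of $B$ (Definition \ref{defn--small}).

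\begin{thm}\label{thm--moriwaki}
There is a number $c>0$, depending only on $n$ and $I$, such that every $f$ as in Theorem \ref{thm--main} satisfies
$$h(f)\geq c\sum_{B}\frac{\epsilon(B)^{n-1}\vol(B)}{\delta(B)},$$
where $B$ runs over the small components of all fibers. Moreover, $\epsilon(B)\geq c$ for every $B$.
\end{thm}

For a component of genus $i$ attached by a single node of thickness $k$, the summand is $(2i-1)k$. This has the same order as the corresponding term of Moriwaki's inequality. Our contribution is the case $n\geq2$, where we know of no earlier inequality of this kind.

Zhang uses the Hodge index theorem, and Moriwaki uses a relative Bogomolov inequality. We instead evaluate pluricanonical sections on jets along a multisection. This technique goes back to Arakelov's use of Wronskians \cite{arakelov}, and it is an instance of Bost's method of slopes \cite{bost}. Where the multisection meets a small component, we study the limit linear series on that component, as Eisenbud--Harris \cite{eh} do for curves. The constants are uniform because we apply adjunction and a theorem of Hacon--McKernan--Xu \cite{hmx} to the components of the fibers. Hashizume \cite[proof of Theorem 1.1]{hashizume}, following Birkar \cite{birkar}, uses that device to bound multiplicities of fibers.

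We note two limitations. We do not know whether the square root in Theorem \ref{thm--main} is optimal (see Example \ref{exam--plane}). Also, our inequalities say nothing about fibers that become normal after stable reduction. Hence they do not answer the question of Hacon--Langer \cite{hl} on a uniform lower bound for volumes of foliations, for which see \cite{lz}.

\section{Definitions}

This section fixes the notation and states the results that we quote.

\begin{defn}[Stable family]\label{defn--stable}
A {\em stable family} $f\colon(X,\Delta)\to C$ of relative dimension $n\geq1$ consists of a normal projective variety $X$ of dimension $n+1$, an effective $\Q$-divisor $\Delta$, and a surjective morphism with connected fibers to a smooth projective curve, such that
\begin{itemize}
\item $L:=K_{X/C}+\Delta$ is $\Q$-Cartier and $f$-ample, and
\item $(X,\Delta+F)$ is lc for every fiber $F$.
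\end{itemize}
For a subvariety $Z$ of a fiber we put $\vol(Z)=L^{\dim Z}\cdot Z$. We write $v=L^n\cdot F$ and $h(f)=L^{n+1}$.
\end{defn}

The general fiber is a normal variety, and all fibers are slc pairs (\cite[Section 2.1]{kollar}). In particular, every fiber is reduced, $S_2$, and nodal in codimension one, and $\Supp\Delta$ contains neither a component of a fiber nor a component of its conductor. Let $X^\circ\subset X$ be the locus where $f$ is smooth. Its complement has codimension at least two.

\begin{defn}[Node and thickness]\label{defn--node}
A {\em node} of $f$ is an $(n-1)$-dimensional irreducible component $D$ of the singular locus of a fiber. There are finitely many nodes.

Let $t$ be a local parameter of $C$ at $f(D)$. By the Morse lemma with parameters, near a general point of $D$ the variety $X$ is given analytically by $uw=\varphi(t,z_1,\dots,z_{n-1})$ with $\varphi(0,z)=0$. Since $X$ is normal, $\varphi\neq0$. Hence, at a general point of $D$, we may choose coordinates such that
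\begin{equation}\label{eq--node}
X=\{uw=t^{k}\}\times\mathbb{C}^{n-1}\quad\text{and}\quad\Delta=0.
\end{equation}
The integer $k_D:=k\geq1$ is the {\em thickness} of $D$. We write $\fJ=(u,w)$ for the Jacobian ideal of $f$ at such a point.
\end{defn}

For an ample $\Q$-divisor $A$ on a projective scheme, the {\em Seshadri constant} $\epsilon(A,x)$ is the infimum of $(A\cdot P)/\mult_xP$ over the irreducible curves $P$ through $x$. If $x$ is a smooth point, then every subvariety $Z$ satisfies
\begin{equation}\label{eq--seshadri}
A^{\dim Z}\cdot Z\geq\epsilon(A,x)^{\dim Z}\mult_xZ
\end{equation}
by \cite[Proposition 5.1.9]{laz}.

\begin{defn}[Invariants of a small component]\label{defn--small}
Let $B$ be a component of a fiber, let $B^\nu$ be its normalization, and let $L_B$ be the pullback of $L$ to $B^\nu$. Suppose that $B$ is small, that is, $\vol(B)\leq v/2$. Let $\mathcal N(B)$ be the set of nodes that lie both on $B$ and on another component. This set is not empty, because the fiber is reducible and connected in codimension one. Each $D\in\mathcal N(B)$ is the birational image of a unique prime divisor $D'$ on $B^\nu$. We put
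$$D_B=\sum_{D\in\mathcal N(B)}\frac{D'}{k_D},\qquad
\delta(B)=L_B^{n-1}\cdot D_B=\sum_{D\in\mathcal N(B)}\frac{\vol(D)}{k_D},\qquad
k(B)=\min_{D\in\mathcal N(B)}k_D.$$
Finally, $\epsilon(B)$ is the supremum of the numbers $\epsilon$ such that $\epsilon(L_B,x)\geq\epsilon$ for all $x$ in some dense open subset of $B^\nu$.
\end{defn}

We rely on the following two theorems.

\begin{thm}[{\cite[Theorem 1.3]{hmx}}]\label{thm--hmx}
For a positive integer $d$ and a DCC set $J\subset[0,1]$, there is a positive integer $m$ with the following property. If $(V,\Gamma)$ is a projective lc pair of dimension $d$ with coefficients in $J$, and $K_V+\Gamma$ is big, then $|\lfloor m(K_V+\Gamma)\rfloor|$ defines a birational map.
\end{thm}

\begin{thm}[{\cite[Theorem 1.1]{fujino}}]\label{thm--nef}
Let $(Y,\Gamma)$ be a projective lc pair and let $g\colon Y\to C$ be a surjective morphism to a smooth projective curve. If $m>0$ and $m(K_Y+\Gamma)$ is Cartier, then $g_*\cO_Y(m(K_{Y/C}+\Gamma))$ is nef.
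\end{thm}

For a stable family, it follows that $E_m:=f_*\cO_X(mL)$ is nef whenever $mL$ is Cartier. Hence $L$ is nef, and $L+\eta F$ is ample for every rational $\eta>0$.

We also use standard facts on vector bundles over a smooth projective curve (\cite[Chapter 6]{laz}). Pullbacks, tensor powers, and exterior powers of nef bundles are nef. The target of a generically surjective map from a nef bundle is nef. The degree of a subsheaf of a nef bundle is at most the degree of the bundle. The maximal slope satisfies $\mu_{\max}(\Sym^jW)\leq j\mu_{\max}(W)$.

For a line bundle $M$, we denote by $\cP^j(M)$ the sheaf of principal parts of order $j$ relative to $f$. Its fiber at a point $x$ of a fiber $F$ is $M\otimes\cO_{F}/\mathfrak m_x^{j+1}$. On $X^\circ$ it is locally free, and the kernel of $\cP^j(M)\to\cP^{j-1}(M)$ is $\Sym^j\Omega_{X/C}\otimes M$.

\begin{defn}[The constants $m_0$ and $m_1$]\label{defn--const}
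Fix $n$ and $I$. For any component $B$ of a fiber, adjunction gives an lc pair $(B^\nu,\Delta_B)$ with $K_{B^\nu}+\Delta_B\sim_{\Q}L_B$. The prime divisors lying over nodes have coefficient one in $\Delta_B$. A second adjunction gives an lc pair on the normalization of each such divisor, and its log canonical class is again the pullback of $L$. The coefficients of all these pairs lie in a DCC set $J\supset I\cup\{1\}$ that depends only on $I$ (see \cite[Sections 3 and 4]{hmx}).

Let $m_0$ be a common multiple of the integers given by Theorem \ref{thm--hmx} for this $J$ and $1\leq d\leq n$. Put $m_1=1+(n+1)m_0$.
\end{defn}

\section{Proofs of main results}

In this section $f\colon(X,\Delta)\to C$ is a stable family as in Theorem \ref{thm--main}. We begin with two consequences of Theorem \ref{thm--hmx}.

\begin{lem}\label{lem--general}
Let $(V,\Gamma)$ be a projective lc pair of dimension $d$, where $1\leq d\leq n$. Assume that the coefficients of $\Gamma$ lie in $J$ and that $A=K_V+\Gamma$ is an ample $\Q$-divisor.
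\begin{enumerate}
\item We have $\epsilon(A,x)\geq1/m_0$ for all $x$ in a dense open subset of $V$.
\item If $d=n$, then there is a $\Q$-divisor $G\sim_{\Q}m_1A$ such that $G\geq\Gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a smooth dense open subset of $V\setminus\Supp\Gamma$ on which $|\lfloor m_0A\rfloor|$ is free and defines an embedding. Let $x$ be a point of this subset and let $P$ be a curve through $x$. Some member $H$ of the linear system passes through $x$ and does not contain $P$. Then $H+\{m_0\Gamma\}\sim_{\Q}m_0A$ is effective and does not contain $P$. Hence $m_0A\cdot P\geq\mult_xP$, which proves (1).

For (2), choose sections $s_0,\dots,s_n$ of $\lfloor m_0A\rfloor$ such that the ratios $s_i/s_0$ with $i\geq1$ are algebraically independent. Then
$$s_0^{n+1}\,d(s_1/s_0)\wedge\dots\wedge d(s_n/s_0)$$
is a nonzero regular section of $K_V+(n+1)\lfloor m_0A\rfloor$ on the smooth locus. We obtain $G$ by adding $\Gamma+(n+1)\{m_0\Gamma\}$ to its divisor of zeros.
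\end{proof}

\begin{lem}\label{lem--slope}
There is a dense open subset $U\subset X^\circ$ such that every smooth projective curve $P\subset X^\circ$ meeting $U$ satisfies
$$\mu_{\max}(\Omega_{X/C}|_P)\leq m_1\,L\cdot P.$$
\end{lem}

\begin{proof}
Let $\rho\colon Y\to X$ be a log resolution of $(X,\Delta)$. Let $\Gamma$ be the sum of $\rho^{-1}_*\Delta$ and the reduced exceptional divisor. By Theorem \ref{thm--nef}, applied to the boundary $\frac1{m_0}\lfloor m_0\Gamma\rfloor$, the bundle
$$E'=(f\circ\rho)_*\cO_Y(m_0K_{Y/C}+\lfloor m_0\Gamma\rfloor)$$
is nef. Put $M=\cO_{X^\circ}(m_0K_{X/C}+\lfloor m_0\Delta\rfloor)$. Pushing sections forward by $\rho$ and taking $1$-jets, we get a map $f^*E'\to\cP^1(M)$ on $X^\circ$. By Theorem \ref{thm--hmx}, these sections define a birational map on the general fiber. Hence the map is surjective on a dense open subset $U\subset X^\circ\setminus\Supp\Delta$.

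Suppose that $P$ meets $U$. Then $\cP^1(M)|_P$ and its quotient $M|_P$ are nef. For a nonzero subsheaf $W\subset\Omega_{X/C}|_P$, the sheaf $W\otimes M$ is contained in $\cP^1(M)|_P$. Since $P\not\subset\Supp\Delta$, we get
$$\deg W\leq\deg(W\otimes M)\leq K_{X/C}\cdot P+(n+1)M\cdot P\leq m_1L\cdot P.$$
The lemma follows because $L\cdot P\geq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm--moriwaki}]
Lemma \ref{lem--general}(1) gives $\epsilon(B)\geq1/m_0$. For each small component $B$, fix a number $\epsilon_B\geq1/m_0$ and a dense open subset $B^\circ\subset B\cap X^\circ$ such that $\epsilon(L_B,x)\geq\epsilon_B$ on $B^\circ$. It suffices to prove the inequality with $\epsilon_B$ in place of $\epsilon(B)$.

Fix a rational number $\eta>0$. Let $P$ be the intersection of $n$ general members of a very ample multiple of $L+\eta F$. Then $P$ is a smooth irreducible curve in $X^\circ$ that dominates $C$ and meets the set $U$ of Lemma \ref{lem--slope}. It meets each small component $B$ transversally, at points of $B^\circ$.

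Let $m$ be large and divisible, and put $r=\rank E_m$. We have $r=(v+o(1))m^n/n!$.

\begin{stepa}
We first bound the total degeneracy of the jet maps along $P$.

Let $E^0$ be the pullback of $E_m$ to $P$. For $j\geq1$, let $E^j$ be the kernel of $E^0\to\cP^{j-1}(\cO_X(mL))|_P$. The geometric generic fiber of $f$ is integral, so $E^j=0$ for $j\gg0$. Define $S\geq0$ by
$$rmS=\sum_{j\geq1}\rank E^j=\sum_{j\geq0}j\rank(E^j/E^{j+1}).$$
Thus $mS$ is the average vanishing order at the generic point of $P$. We will not need any bound on $S$, since it cancels in Step \ref{step--combine}.

The sheaf $E^j/E^{j+1}$ embeds in $(\Sym^j\Omega_{X/C}\otimes\cO_X(mL))|_P$. Let $G^j$ be its saturation. For $q\in P$, let $\ell_q$ be the sum over $j$ of the lengths of $G^j/(E^j/E^{j+1})$ at $q$. Since $\deg E^0\geq0$, Lemma \ref{lem--slope} gives
\begin{equation}\label{eq--global}
\sum_{q\in P}\ell_q\leq\sum_j\deg G^j\leq\sum_j(\rank G^j)(m+jm_1)\,L\cdot P\leq m_1rm(1+S)\,L\cdot P.
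\end{equation}
\end{stepa}

\begin{stepa}
Next we construct the limit linear series on a small component.

Fix a small component $B$ and a point $q\in P\cap B$. Write $b=\vol(B)$ and $\delta=\delta(B)$. The map $P\to C$ is unramified at $q$, so we may identify the analytic local rings of $P$ at $q$ and of $C$ at $f(q)$ with $R=\mathbb{C}\{t\}$. The elements of $\Lambda=E_m\otimes R$ are the germs of sections of $mL$ along the fiber containing $B$.

Let $\Lambda'\subset\Lambda[1/t]$ consist of the elements with no pole along $B$. They are holomorphic near $q$, so they have jets along $P$. For $j\gg0$ the $j$-jet map embeds $\Lambda'$ in a free $R$-module of finite rank. Hence $\Lambda'$ is free of rank $r$. Choose a basis $s_1,\dots,s_r$ of $\Lambda$ and integers $a_i\geq0$ such that the elements $t^{-a_i}s_i$ form a basis of $\Lambda'$.

Filter $\Lambda$ and $\Lambda'$ by the order of vanishing along $P$. The $j$-th graded piece of $\Lambda'$ lies between $(E^j/E^{j+1})\otimes R$ and $G^j\otimes R$. Therefore
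\begin{equation}\label{eq--length}
\ell_q\geq\operatorname{length}(\Lambda'/\Lambda)=\sum_ia_i.
\end{equation}

The fiber is reduced, so restriction to $B$ embeds $V=\Lambda'/t\Lambda'$ in the space of meromorphic sections of $mL_B$. The sections $\sigma_i=(t^{-a_i}s_i)|_B$ form a basis of $V$. We claim that
\begin{equation}\label{eq--poles}
\sigma_i\in H^0\bigl(B^\nu,\,mL_B+\lfloor a_iD_B\rfloor\bigr).
\end{equation}
Since $X$ is normal, $t^{-a_i}s_i$ is holomorphic at every point of $B$ that lies on no other component. At a general point of $D\in\mathcal N(B)$, use the coordinates (\ref{eq--node}) with $B=\{u=t=0\}$. Expand $s_i$ in $u,w,t,z$ and substitute $u=t^{k_D}/w$. The coefficient of $t^{a_i}$ then has a pole of order at most $a_i/k_D$ along $w=0$. Thus (\ref{eq--poles}) holds in codimension one, and hence everywhere on the normal variety $B^\nu$.
\end{stepa}

\begin{stepa}
We show that
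\begin{equation}\label{eq--first}
\delta\sum_ia_i\geq rm\,(\epsilon_B^{n-1}S-b).
\end{equation}

The elements of $\Lambda'$ that vanish to order at least $j$ along $P$ form a saturated submodule whose rank is $\rank E^j$. Its image in $V$ has dimension $\rank E^j$, and it consists of sections of multiplicity at least $j$ at $q$.

Consider two filtrations of $V$: one by the multiplicity at $q$, and one by the subspaces $V_a$ spanned by the $\sigma_i$ with $a_i\leq a$. Two filtrations of a finite-dimensional vector space have a common adapted basis. Hence there is a basis $\sigma'_1,\dots,\sigma'_r$ of $V$ with $\sigma'_i\in V_{a_i}$ and
$$\sum_i\mult_q\sigma'_i\geq\sum_{j\geq1}\rank E^j=rmS.$$
By (\ref{eq--poles}), $\sigma'_i$ defines an effective divisor linearly equivalent to $mL_B+\lfloor a_iD_B\rfloor$. Applying (\ref{eq--seshadri}) to this divisor, we get
$$\epsilon_B^{n-1}\mult_q\sigma'_i\leq mb+a_i\delta.$$
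Summing over $i$ gives (\ref{eq--first}).
\end{stepa}

\begin{stepa}
We now use that $B$ is small to show that
\begin{equation}\label{eq--second}
\delta\sum_ia_i\geq\frac{rmb}{12n}.
\end{equation}

Put $\tau=b/(3n\delta)$. Let $\mu\colon Y\to B^\nu$ be a resolution, and choose an effective Cartier divisor $Q\geq D_B$ on $B^\nu$. Let $D_Y$ be the sum of $\mu^{-1}_*D_B$ and the exceptional part of $\mu^*Q$. Then $(\mu^*L_B)^{n-1}\cdot D_Y=\delta$. By (\ref{eq--poles}), every $\sigma_i$ with $a_i\leq\tau m$ is a section of $\lfloor m(\mu^*L_B+\tau D_Y)\rfloor$.

For a big $\Q$-divisor $M$ and a nef $\Q$-divisor $N$ on $Y$, we have $\vol(M)(N^n)^{n-1}\leq(M\cdot N^{n-1})^n$. This follows from the Khovanskii--Teissier inequality and Fujita approximation (\cite[Sections 1.6 and 11.4]{laz}). Thus
$$\vol(\mu^*L_B+\tau D_Y)\leq\frac{(b+\tau\delta)^n}{b^{n-1}}=b\Bigl(1+\frac1{3n}\Bigr)^n<\frac75\,b\leq\frac7{10}\,v.$$
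The $\sigma_i$ are linearly independent and $m$ is large, so at most $3r/4$ of the $a_i$ satisfy $a_i\leq\tau m$. Hence $\sum_ia_i\geq r\tau m/4$, which is (\ref{eq--second}).
\end{stepa}

\begin{stepa}\label{step--combine}
Finally we combine the estimates.

Put $y=\delta\sum_ia_i/(rm)$. By (\ref{eq--second}) we have $b\leq12ny$, and then (\ref{eq--first}) gives $\epsilon_B^{n-1}S\leq(1+12n)y$. By (\ref{eq--seshadri}) we have $b\geq\epsilon_B^n\geq\epsilon_B^{n-1}/m_0$, so $\epsilon_B^{n-1}\leq12nm_0y$. Put $m_2=1+12n+12nm_0$. Adding the two bounds and using (\ref{eq--length}), we obtain
$$\ell_q\geq\frac{rm(1+S)}{m_2}\cdot\frac{\epsilon_B^{n-1}}{\delta(B)}.$$
There are finitely many small components, so one $m$ works for all of them. We insert this bound in (\ref{eq--global}) and cancel $rm(1+S)$. The result is
$$L\cdot P\geq\frac1{m_1m_2}\sum_B\frac{\epsilon_B^{n-1}}{\delta(B)}\,(P\cdot B).$$
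\end{stepa}

The class of $P$ is a positive multiple of $(L+\eta F)^n$. Letting $\eta$ tend to zero, we obtain the theorem with $c=1/(m_1m_2)$.
\end{proof}

To remove $\delta(B)$ from Theorem \ref{thm--moriwaki}, we need a bound for the nodes. For $n=1$ and $\Delta=0$, such a bound follows from \cite{ch} and \cite{xiao}.

\begin{prop}\label{prop--nodes}
Put $m_3=2+8(n+1)m_1$. Then $\sum_Dk_D\vol(D)\leq m_3^2\,h(f)$, where $D$ runs over all nodes.
\end{prop}

\begin{proof}
For each component $B$ of a fiber that contains a node, choose $G_B\sim_{\Q}m_1L_B$ with $G_B\geq\Delta_B$ by Lemma \ref{lem--general}(2). For each node $D$, choose a dense open subset $D^\circ$ on which (\ref{eq--node}) holds. A point of $D^\circ$ has two preimages in the normalization of the fiber. After shrinking $D^\circ$, we may assume that each such preimage $x'\in B^\nu$ has the following properties:
\begin{itemize}
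\item the only component of $G_B$ through $x'$ is the divisor lying over $D$, and
\item if $n\geq2$, then $L$ has Seshadri constant at least $1/m_0$ at $x'$ on the normalization of that divisor.
\end{itemize}
The second property comes from Lemma \ref{lem--general}(1).

Let $Z$ be the union of the sets $D^\circ$. For an irreducible curve $P\subset X$ contained in no node, let $\ord_P\fJ$ be the sum of the orders of $\fJ$ along all branches of $P$ at points of $Z$. In the first three steps we prove
\begin{equation}\label{eq--curves}
m_3\,L\cdot P\geq\ord_P\fJ.
\end{equation}
Since $L$ is nef, we may assume that $P$ meets $Z$.

\begin{stepb}\label{step--vertical}
Suppose that $P$ lies in a fiber.

Then $P$ lifts birationally to a curve $P'$ on some $B^\nu$. By the first property above, $P'\not\subset\Supp G_B$. At a point over $Z$, the ideal $\fJ$ pulls back to the ideal of the divisor lying over the node, and that divisor has coefficient at least one in $G_B$. Hence
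$$m_1L\cdot P=G_B\cdot P'\geq\ord_P\fJ.$$
\end{stepb}

\begin{stepb}\label{step--jets}
Let $x\in D^\circ$ lie in the fiber $F$. We show that
$$f^*E_m\longrightarrow\cP^{j}(\cO_X(mL)),\qquad m=2m_1(j+1),$$
is surjective near $x$ whenever $j+1$ is large and divisible.

Let $T\subset F$ be an irreducible curve through $x$. If $T\not\subset D$, then Step \ref{step--vertical} gives $m_1L\cdot T\geq\mult_xT$. If $T\subset D$, consider the closure of the preimage of $T\cap D^\circ$ in the normalized divisors lying over $D$. It has degree $2L\cdot T$, and its multiplicity at a preimage of $x$ is $\mult_xT$. Hence $2m_0L\cdot T\geq\mult_xT$. Since $m_1\geq2m_0$, we get $\epsilon(L|_F,x)\geq1/m_1$.

Let $\rho$ be the blow-up of $F$ at $x$, with exceptional Cartier divisor $\Xi$. Then $2m_1\rho^*L-\Xi$ is ample. For $j\gg0$, the direct image of $\cO(-(j+1)\Xi)$ is $\mathfrak m_x^{j+1}$ and its higher direct images vanish. Serre vanishing therefore gives $H^1(F,\cO_F(mL)\otimes\mathfrak m_x^{j+1})=0$. Moreover, $E_m\to H^0(F,\cO_F(mL))$ is surjective for large divisible $m$. So our map is surjective on the fiber at $x$, and Nakayama's lemma gives the assertion.
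\end{stepb}

\begin{stepb}
Suppose that $P$ dominates $C$.

Choose $x\in P\cap Z$, and take $j$ and $m$ as in Step \ref{step--jets}. By (\ref{eq--node}), the generic point of $P$ lies in $X^\circ\setminus\Supp\Delta$. Put
$$N=\binom{n+j}{n},\qquad N'=\sum_{\alpha\in\mathbb{Z}_{\geq0}^n,\ |\alpha|\leq j}\alpha_1=\frac{Nj}{n+1}.$$
The maximal minors of the jet map define a homomorphism
$$W\colon\textstyle\bigwedge^Nf^*E_m\longrightarrow\det\cP^j(\cO(mL))=\cO(NmL+N'K_{X/C})$$
on $X^\circ$. It is nonzero at the generic point of $P$.

We compute $W$ near an arbitrary point of $Z$, in the coordinates (\ref{eq--node}). The commuting vector fields $\theta=u\partial_u-w\partial_w$ and $\partial_{z_1},\dots,\partial_{z_{n-1}}$ form a frame of $T_{X/C}$ on $X^\circ$. The dual $n$-form extends to a generator of $\cO_X(K_{X/C})$. After trivializing $mL$, the values of $W$ are, up to a nonzero constant, the determinants
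$$\det\bigl(\theta^a\partial_z^\beta s_i\bigr)_{a+|\beta|\leq j,\ 1\leq i\leq N}.$$

Let $p_a$ be the monic polynomial of degree $a$ whose roots are the first $a$ terms of $0,1,-1,2,-2,\dots$. Replacing each $\theta^a$ by $p_a(\theta)$ does not change the determinant. Every holomorphic function is a series in the monomials $u^l$ and $w^l$, with coefficients that are functions of $t$ and $z$. The operator $\theta$ multiplies these terms by $l$ and $-l$ respectively, so $p_a(\theta)$ kills those with $l<\lceil a/2\rceil$. Thus the row indexed by $(a,\beta)$ has entries in $\fJ^{\lceil a/2\rceil}$. It follows that $W$ takes values in $\fJ^{\lceil N'/2\rceil}$.

Choose $e>0$ such that $e\Delta$ is integral and $eL$ is Cartier. Compose $W^{\otimes e}$ with the inclusion given by $eN'\Delta$. Since $X$ is normal and $X\setminus X^\circ$ has codimension at least two, the composite extends to a homomorphism
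$$\bigl(\textstyle\bigwedge^Nf^*E_m\bigr)^{\otimes e}\longrightarrow\cO_X\bigl(e(Nm+N')L\bigr)$$
on $X$. Its pullback to the normalization of $P$ is nonzero and has nef source, so its image has nonnegative degree. Hence
$$(Nm+N')\,L\cdot P\geq\frac{N'}2\ord_P\fJ.$$
Since $Nm/N'=(n+1)m/j\leq4(n+1)m_1$, this proves (\ref{eq--curves}).
\end{stepb}

\begin{stepb}
We conclude by restricting to a surface.

Let $H$ be a very ample multiple of $L+\eta F$, and let $\Sigma$ be the intersection of $n-1$ general members of $|H|$. This irreducible surface meets each node $D$ transversally in $H^{n-1}\cdot D$ points of $D^\circ$. Let $\mathfrak a\subset\cO_\Sigma$ be the ideal that equals $\fJ\cO_\Sigma$ at these points and is trivial elsewhere. At a point of $\Sigma\cap D$, the surface $\Sigma$ is Cohen--Macaulay and $\mathfrak a$ has colength $k_D$. So the Hilbert--Samuel multiplicity of $\mathfrak a$ there is at least $k_D$.

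Let $\rho\colon\Sigma'\to\Sigma$ be the blow-up of $\mathfrak a$, and write $\mathfrak a\cO_{\Sigma'}=\cO(-\Xi)$. The divisor $m_3\rho^*L-\Xi$ is positive on exceptional curves, and by (\ref{eq--curves}) it is nonnegative on all other curves. Hence its self-intersection is nonnegative, which gives
$$m_3^2\,L^2\cdot H^{n-1}\geq-\Xi^2\geq\sum_Dk_D\,H^{n-1}\cdot D.$$
\end{stepb}

Rescaling $H$ and letting $\eta$ tend to zero, we obtain the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm--main}]
For a small component $B$, put $s(B)=\sum_{D\in\mathcal N(B)}k_D\vol(D)$. Then $k(B)^2\delta(B)\leq s(B)$. A node lies on at most two components, so Proposition \ref{prop--nodes} gives $\sum_Bs(B)\leq2m_3^2h(f)$. Theorem \ref{thm--moriwaki} and the bound $\epsilon(B)\geq1/m_0$ give $\sum_B\vol(B)/\delta(B)\leq m_0^{n-1}m_1m_2\,h(f)$. By the Cauchy--Schwarz inequality,
$$\sum_Bk(B)\sqrt{\vol(B)}\leq\Bigl(\sum_Bs(B)\Bigr)^{1/2}\Bigl(\sum_B\frac{\vol(B)}{\delta(B)}\Bigr)^{1/2}\leq\gamma\,h(f),$$
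where $\gamma=m_3\sqrt{2m_0^{n-1}m_1m_2}$.

If one component of largest volume is discarded from each fiber, then every remaining component is small. The last assertion follows by squaring the inequality above.
\end{proof}

\section{Examples}

The examples below are families of curves with $\Delta=0$. Taking the product with a fixed manifold with ample canonical divisor multiplies $h(f)$ and the volumes of the components by fixed constants. So the examples exist in every dimension.

\begin{exam}[The CM degree does not bound the volume of the fibers]\label{exam--abelian}
Let $C$ be an elliptic curve and put $\Theta=C\times\{0\}+\{0\}\times C$. Let $X\to C\times C$ be the double cover branched along a smooth curve $R\in|2\Theta|$. Then $K_X$ is ample and $K_X^2=4$.

For a positive integer $a$, let $f_a\colon X\to C$ be induced by $(x,y)\mapsto y-ax$. For all but finitely many $a$, the slope $a$ is not a branch value of the Gauss map of $R$. Then $R$ meets each curve $y-ax=\text{const}$ with multiplicities at most two, so the fibers of $f_a$ are nodal. Thus $f_a$ is a stable family with $h(f_a)=4$ and $v=2(1+a^2)$.
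\end{exam}

\begin{exam}[The exponent cannot exceed one]\label{exam--plane}
Let $d\geq2$. Take a general pencil of plane curves of degree $2d$ through a transversal union of two smooth curves of degree $d$. All its members are nodal, and blowing up the base points gives a stable family $f$ over $\mathbb{P}^1$ with $h(f)=3(2d-1)(2d-3)$. The two curves of degree $d$ are small components of volume $d(2d-3)$.

Therefore $\sqrt{\vol(B)}$ in Theorem \ref{thm--main} cannot be replaced by $\vol(B)^\alpha$ for any $\alpha>1$. The best exponent lies between $1/2$ and $1$.
\end{exam}

\begin{thebibliography}{99}

\bibitem{arakelov} S.~Ju.~Arakelov, Families of algebraic curves with fixed degeneracies, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{35} (1971).

\bibitem{birkar} C.~Birkar, Boundedness and volume of generalised pairs, arXiv:2103.14935.

\bibitem{bost} J.-B.~Bost, Algebraic leaves of algebraic foliations over number fields, Publ. Math. IH\'ES \textbf{93} (2001).

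\bibitem{ctv} G.~Codogni, L.~Tasin, F.~Viviani, Slope inequalities for KSB-stable and K-stable families, Proc. Lond. Math. Soc. \textbf{126} (2023).

\bibitem{ch} M.~Cornalba, J.~Harris, Divisor classes associated to families of stable varieties, with applications to the moduli space of curves, Ann. Sci. \'Ecole Norm. Sup. \textbf{21} (1988).

\bibitem{eh} D.~Eisenbud, J.~Harris, Limit linear series: basic theory, Invent. Math. \textbf{85} (1986).

\bibitem{fujino} O.~Fujino, Notes on the weak positivity theorems, in: Algebraic varieties and automorphism groups, Adv. Stud. Pure Math. \textbf{75}, 2017.

\bibitem{hl} C.~D.~Hacon, A.~Langer, On birational boundedness of foliated surfaces, J. Reine Angew. Math. \textbf{770} (2021).

\bibitem{hmx} C.~D.~Hacon, J.~McKernan, C.~Xu, ACC for log canonical thresholds, Ann. of Math. \textbf{180} (2014).

\bibitem{hashizume} K.~Hashizume, A note on lc-trivial fibrations, arXiv preprint (2022).

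\bibitem{kollar} J.~Koll\'ar, Families of varieties of general type, Cambridge Tracts in Math. \textbf{231}, Cambridge University Press, 2023.

\bibitem{laz} R.~Lazarsfeld, Positivity in algebraic geometry I, II, Springer, 2004.

\bibitem{lz} X.~L\"u, J.~Zhang, The volume of foliations induced by hyperelliptic fibrations, arXiv:2612.30027.

\bibitem{moriwaki} A.~Moriwaki, Relative Bogomolov's inequality and the cone of positive divisors on the moduli space of stable curves, J. Amer. Math. Soc. \textbf{11} (1998).

\bibitem{px} Zs.~Patakfalvi, C.~Xu, Ampleness of the CM line bundle on the moduli space of canonically polarized varieties, Algebr. Geom. \textbf{4} (2017).

\bibitem{xiao} G.~Xiao, Fibered algebraic surfaces with low slope, Math. Ann. \textbf{276} (1987).

\bibitem{zhang} S.~Zhang, Admissible pairing on a curve, Invent. Math. \textbf{112} (1993).

\end{thebibliography}

\end{document}
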